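\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{Thm}{Theorem}
\renewcommand{\theThm}{\Alph{Thm}}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newcommand{\W}{\mathcal W}
\newcommand{\G}{\mathcal G}
\newcommand{\V}{\mathcal V}
\newcommand{\K}{\mathcal K}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dist}{\operatorname{dist}}

\title{Exponential Mixing of Accessible Perturbations of Linear Automorphisms and Other Affine Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that accessibility implies exponential mixing of all orders, and hence the Bernoulli property, for smooth, volume preserving, dynamically coherent diffeomorphisms with narrow spectrum. This covers every accessible conservative perturbation of a partially hyperbolic affine map, in any center dimension.
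\end{abstract}

\section{Introduction}

Let $f$ be a diffeomorphism of a closed connected manifold $M$ preserving a smooth probability volume $\mu$. We want to know when H\"older functions satisfy
\begin{equation}\label{mix}
\Bigl|\int\varphi\cdot\psi\circ f^n\,d\mu-\int\varphi\,d\mu\int\psi\,d\mu\Bigr|\le Ce^{-\gamma n}\|\varphi\|\,\|\psi\|.\tag{$\star$}
\end{equation}

This is classical for Anosov diffeomorphisms \cite{Bo}. For ergodic automorphisms of the torus it follows from Fourier series and Katznelson's lemma \cite{Kat}. When there are eigenvalues of modulus one, neither argument applies to perturbations.

The perturbations are still partially hyperbolic, and for such maps the basic hypothesis is \emph{accessibility}: any two points are joined by a path made of stable and unstable segments. Under center bunching it implies the Kolmogorov property, by Burns and Wilkinson \cite{BW}. It also makes the periodic cycle functionals of \cite{KK} the only obstruction to the cohomological equation, by Wilkinson \cite{Wi}. Correa \cite{Co} proved the corresponding statement for jointly integrable perturbations of toral automorphisms. These results give no rate of mixing, and they do not give the Bernoulli property.

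Exponential mixing is conjectured to be typical among conservative partially hyperbolic systems (see \cite{DD}). Outside the algebraic setting, the known proofs use special center dynamics. Either the center is isometric, as for Anosov flows \cite{Do98,Li,TZ} and compact group extensions \cite{Do02,Fr}, or it is hyperbolic on average \cite{Do00,DD}, or the map is a skew product whose fiber dynamics comes from a group action (see \cite{DQ} and its references). The closest result to ours is that of Tsujii and Zhang \cite{TZ}, who treat all smooth mixing Anosov flows in dimension three.

We show that near algebraic systems accessibility alone is enough. Let $\Lambda\subset\R\setminus\{0\}$ be finite. We say that $f$ has \emph{$(\Lambda,\eps)$-spectrum} if there is a continuous invariant splitting $TM=\bigoplus_{\chi\in\Lambda\cup\{0\}}E^\chi$, with $E^c=E^0\ne0$, such that
\[
C^{-1}e^{(\chi-\eps)n}\|v\|\le\|Df^nv\|\le Ce^{(\chi+\eps)n}\|v\|\qquad(v\in E^\chi,\ n\ge0).
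\]
We write $E^s$ and $E^u$ for the sums over $\chi<0$ and $\chi>0$. The map is \emph{dynamically coherent} if $E^c\oplus E^s$ and $E^c\oplus E^u$ are tangent to invariant foliations.

\begin{Thm}\label{main}
Given $\Lambda$ and a dimension $d$ there is $\eps>0$ with the following property. Let $f$ be a $C^\infty$ volume preserving diffeomorphism of a closed connected $d$-manifold which has $(\Lambda,\eps)$-spectrum, is dynamically coherent and is accessible. Then for each $\theta\in(0,1)$ there are $C,\gamma>0$ such that \eqref{mix} holds with the $C^\theta$ norms.

In fact $\psi$ only needs to be a bounded Borel function which is $C^\theta$ along stable leaves, and $\|\psi\|$ can be taken to be the corresponding norm.
\end{Thm}

The center may have any dimension, its dynamics may be nonlinear, and its Lyapunov exponents may have any signs or vanish. Since $\eps$ does not depend on how accessible $f$ is, the theorem applies on a whole neighborhood of maps that are not accessible themselves.

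\begin{Cor}\label{affine}
Let $F$ be a partially hyperbolic affine map of a compact quotient of a connected Lie group by a lattice, for instance a toral automorphism, or the product of such a map with the identity of a closed connected manifold. Take as center the directions of zero exponent. Then every accessible, volume preserving, $C^\infty$ diffeomorphism which is $C^1$-close enough to $F$ satisfies \eqref{mix}.
\end{Cor}

For a pseudo-Anosov toral automorphism with two dimensional center, the dichotomy of Rodriguez Hertz \cite[Theorem 5.1]{RH} therefore says that each smooth conservative perturbation is exponentially mixing or is one of the jointly integrable maps studied in \cite{Co}.

\begin{Cor}\label{stat}
A diffeomorphism as in Theorem~\ref{main} is Bernoulli and exponentially mixing of all orders. For a real H\"older function $\varphi$ exactly one of the following holds:
\begin{itemize}
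\item its periodic cycle functionals vanish, and $\varphi=u\circ f-u+\mathrm{const.}$ with $u$ H\"older;
\item its Birkhoff sums satisfy the central limit theorem with positive variance.
\end{itemize}
\end{Cor}

For symplectic perturbations on $\mathbb T^4$ the Bernoulli property is due to Avila and Viana \cite{AV}. Accessibility cannot be weakened to essential accessibility in Theorem~\ref{main} (\S\ref{toy}). Our proof needs the narrow spectrum, and it leaves the general center bunched case open.

We prove Theorem~\ref{main} by showing that a random walk with short stable and unstable steps smooths functions along the center. Its motion in the center is a product of holonomies around small $su$-quadrilaterals, which we call \emph{central loops}. Up to a negligible error, these are flows of vector fields which depend on the two sides through finite dimensional spaces of functions (\S\ref{nf}). At most scales these functions oscillate as regularly as polynomials do (\S\ref{good}), and this gives Fourier decay (\S\ref{dolg}). Accessibility forces the vector fields to satisfy H\"ormander's condition, with exponents that depend only on $\Lambda$ and $d$ (\S\ref{horm}). A bounded number of steps then produces a density (\S\ref{nil}).

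Several ideas are borrowed. Describing non-integrability by jets in normal form coordinates comes from the templates of \cite{TZ}; see also \cite{EPZ}. The argument of \S\ref{dolg} is a version of Dolgopyat's method \cite{Do98}, in the form given by Dyatlov and Jin \cite{DJ}. Lifting vector fields to a free nilpotent group to obtain smoothing comes from \cite{RS,CNSW}.

\section{Preliminaries}

\subsection{Partial Hyperbolicity}

From now on $f$ is as in Theorem~\ref{main} and $c=\dim E^c$. A constant is \emph{structural} if it depends only on $\Lambda$ and $d$. Fix $a\in(0,1]$ and $\bar\chi$ with $4a\le|\chi|\le\bar\chi-1$ for $\chi\in\Lambda$. We use the following conventions.
\begin{itemize}
\item $\eps$ is the last structural constant to be chosen, and $\eps'$ stands for any structural multiple of $\eps$.
\item $\alpha>0$ is a structural exponent. It decreases finitely many times and does not depend on the constants introduced later.
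\item $C$ is large and $\delta'>0$ is small. They may depend on $f$ and change from line to line.
\end{itemize}
The order of all choices is listed in \S\ref{constants}.

We use an adapted metric, scaled so that unit balls are much smaller than the scale of the local product structure. The unit ball of a leaf is $\W^u_1(x)$, and
\[
U_k(x)=f^{-k}\W^u_1(f^kx),\qquad S_k(x)=f^k\W^s_1(f^{-k}x).
\]

We need these standard facts \cite{HPS,PSW,Wi}. The invariant bundles and the strong foliations are $\alpha$-H\"older. The strong foliations are absolutely continuous, with $\alpha$-H\"older Jacobians and conditional densities. For any given $r$ and small $\eps$, the leaves of $\W^{cs}$ and $\W^{cu}$ are uniformly $C^r$, the strong foliations are uniformly $C^r$ inside them, and all their $r$-jets vary continuously on $M$. Finally $f$ is center bunched, so it is mixing by \cite{BW}.

Whatever we state for unstable leaves also holds for stable leaves, using $f^{-1}$.

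\subsection{Averages Along Leaves}

A \emph{$u$-operator} is an operator
\[
A\varphi(x)=\int_{\W^u_1(x)}\kappa(x,y)\varphi(y)\,dy,
\]
where $dy$ is leaf volume and $\kappa\ge0$ is $\alpha$-H\"older and vanishes for $d(x,y)\ge1/2$. It is bounded on every $L^p(\mu)$, and its adjoint is a $u$-operator. We call $A^u$ the $u$-operator with $A^u1=1$ whose kernel $\kappa(x,\cdot)$ is proportional to $(\rho-d(x,\cdot))_+$. The operator $A^s$ is defined likewise. The small radius $\rho$ is fixed in \S\ref{one}.

\begin{lem}\label{compare}
Suppose $t=d(x,x')^\alpha e^{\eps'n}$ is small, and let $h:\W^u_1(x)\to\W^u(x')$ be the $cs$-holonomy. There is a $C^1$ embedding $h_n:\W^u_1(x)\to\W^u(x')$ with Jacobian $1+O(t)$ such that the orbits of $y$, $hy$ and $h_ny$ stay $O(t)$-close up to time $n$.

Consequently, if $|F|\le B$ and $|F(y)-F(y')|\le B\max_{0\le i\le n}d(f^iy,f^iy')^\alpha$, then $\|AF\|_{C^\alpha}\le CBe^{\eps'n}$ for every $u$-operator $A$.
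\end{lem}

\begin{proof}
The points $y$ and $hy$ lie in one $cs$-leaf at distance $O(d(x,x')^\alpha)$, and this distance grows at most like $e^{\eps i}$. At time $n$, project each $f^ny$ to the unstable plaque of $f^nhy$ along a fixed smooth field of discs transverse to $E^u$. Since $E^u$ is H\"older, this projection has Jacobian $1+O(t)$. It is injective, being injective at a uniform small scale and close to the holonomy. Pull it back by $f^{-n}$ and compare unstable Jacobians along the two orbits. For the last claim, change variables by $h_n$.
\end{proof}

Let $1=\sum_{j\ge0}\Delta_j$ be a smooth Littlewood--Paley decomposition for a Laplacian which is self-adjoint on $L^2(\mu)$, with $\Delta_j$ at frequency $e^j$. These operators are self-adjoint, have finite rank, preserve zero mean, and are uniformly bounded on every $L^p$. Moreover
\[
\|\Delta_j\varphi\|_\infty\le Ce^{-\alpha j}\|\varphi\|_{C^\alpha},\qquad
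\|\Delta_j\varphi\|_{C^1}\le C\min\bigl\{e^j\|\varphi\|_\infty,\ e^{(d+1)j}\|\Delta_j\varphi\|_2\bigr\}.
\]
If $\varrho$ is supported in a unit ball of a $cu$-leaf, then
\begin{equation}\label{neg}
\Bigl|\int_{\W^{cu}}\varrho\cdot A^s\Delta_jh\Bigr|\le Ce^{-\alpha j}\|\varrho\|_{C^\alpha}\|h\|_\infty .
\end{equation}
Indeed, by absolute continuity the integral equals $\int\tilde\varrho\,\Delta_jh\,d\mu$, with the H\"older norm of $\tilde\varrho$ controlled by that of $\varrho$.

We also need dyadic cubes. On an unstable leaf consider the quasi-metric whose balls are the sets $U_k(x)$. By \cite{Ch,HK} the leaf has nested Borel partitions into \emph{cells of level} $k\ge0$ such that, for each such cell $I$, the set $f^kI$ contains a ball of radius $\rho_1$ and has diameter at most $\rho_2$. Here $\rho_1<1<\rho_2$ are uniform. By bounded distortion each cell has a definite proportion of the volume of its parent.

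\subsection{Gibbs States}

A \emph{$u$-state} is an invariant probability with absolutely continuous conditionals on unstable leaves. The $u$-states form a compact convex set. Their ergodic components are $u$-states, their supports are $u$-saturated, and a set of full measure has full leaf volume in almost every unstable leaf \cite[\S11.2]{BDV}.

We use the following large deviation theorem \cite{Do04,CYZ}. For each neighborhood of the set of $u$-states, the points of $\W^u_1(x)$ whose empirical measure of length $\ell$ lies outside it have leaf volume at most $Ce^{-\delta'\ell}$, uniformly in $x$. (The references state this for one continuous observable; compactness and convexity give this form.)

An \emph{$su$-state} is a $u$-state for both $f$ and $f^{-1}$. The volume is one. By accessibility, almost every ergodic component of an $su$-state has full support. Hence
\begin{equation}\label{full}
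\text{every nonempty open invariant set has full measure for every $su$-state.}
\end{equation}

\subsection{Central Loops}

Fix $x$, and identify its center plaque $\mathcal C$ with a neighborhood of $0\in E^c(x)$ by projecting in the exponential chart. For \emph{labels} $s\in\W^s_1(x)$ and $u\in\W^u_1(x)$ consider the center plaque
\[
\mathcal C(s,u)=\W^{cu}_{loc}(s)\cap\W^{cs}_{loc}(u).
\]
There are two natural maps $\mathcal C\to\mathcal C(s,u)$. The first, $\mathbf a_{s,u}$, is the stable holonomy to $\mathcal C(s,x)$ followed by the unstable holonomy. The second, $\mathbf b_{s,u}$, is the unstable holonomy to $\mathcal C(x,u)$ followed by the stable holonomy. The \emph{central loop} is
\[
H_{s,u}=H^x_{s,u}=\mathbf b_{s,u}^{-1}\circ\mathbf a_{s,u}.
\]
It is uniformly $C^r$, and it is the identity if $s=x$ or $u=x$.

If $y\in\W^s(x)$ is close to $x$, the map $h:\mathcal C\to\mathcal C(y,x)$ is the stable holonomy, and $u'=\W^u_{loc}(y)\cap\W^{cs}_{loc}(u)$, then the definitions give
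\begin{equation}\label{conj}
h^{-1}\circ H^y_{s,u'}\circ h=(H^x_{y,u})^{-1}\circ H^x_{s,u}.
\end{equation}

\section{Central Loops are Smoothing}

Let $\Gamma\subset[0,\infty)$ be the additive semigroup generated by $0$ and the numbers $|\chi|$, $\chi\in\Lambda$. It is discrete. In this section $K\notin\Gamma$ and $q$ are large structural constants, and $r$ is much larger than both.

\subsection{Using Normal Forms to Write the Loops as Polynomials}\label{nf}

Let $\mathcal J\to M$ be the smooth bundle of $r$-jets of foliated discs, where the disc has the dimension of $E^{cs}$ and the leaves have that of $E^s$. In a chart adapted to the splitting, such a disc through a point $p$ has a unique parametrization
\[
(v^s,v^c)\mapsto p+\bigl(v^s,\ v^c+g_1(v^s,v^c),\ g_2(v^s,v^c)\bigr),\qquad g_1(0,\cdot)=0,\quad g_2(0,0)=0,
\]
with leaves $\{v^c=\mathrm{const.}\}$. The point $p$ and the Taylor coefficients of $g_1,g_2$ are local coordinates on $\mathcal J$. The map $f$ acts smoothly on $\mathcal J$. The jet $\sigma(x)$ of $\W^{cs}(x)$, foliated by $\W^s$, is a continuous invariant section.

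Consider the action of $f^{-1}$ on the manifolds $\mathcal J|_{\W^u(x)}$ near the points $\sigma(x)$. Its derivative is block triangular, with diagonal blocks
\[
E^u,\qquad \operatorname{Sym}^i(E^{cs})^*\otimes E^u,\qquad \bigl(\operatorname{Sym}^i(E^{cs})^*/\operatorname{Sym}^i(E^c)^*\bigr)\otimes E^c\qquad(1\le i\le r).
\]
So it is a contraction, and its rates are $\eps'$-close to finitely many nonzero elements of $\Gamma$, which we call \emph{weights}.

We apply the normal form theorem of Guysinsky and Katok \cite{GK}, in the resonance version of Kalinin \cite{Ka}. It says that a continuous family of $C^\infty$ contractions over a compact base, whose spectrum is narrow enough around given weights, is conjugate by a continuous family of $C^\infty$ charts to polynomial automorphisms that are weighted homogeneous.

Let $z_x(u)$ be the coordinates of $\sigma(u)$ in the chart at $\sigma(x)$. By invariance $z_x$ extends to all of $\W^u(x)$, continuously in $(x,u)$, and $z_x(x)=0$. If $P$ is homogeneous of structurally bounded weight $w$, then
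\begin{equation}\label{rates}
P\circ z_x\circ f^{-k}=P_k\circ z_{f^kx},\qquad C^{-1}e^{-(w+\eps')k}\le\frac{\|P_k\|}{\|P\|}\le Ce^{-(w-\eps')k},
\end{equation}
where $P_k$ is homogeneous of the same weight. Indeed, the action on such polynomials is triangular with respect to the ordinary degree, and the diagonal is given by the linear parts. In particular a monomial of weight $w$ in $z_x$ is $O(e^{-(w-\eps')k})$ on $U_k(x)$. We define $z_x(s)$ for $s\in\W^s(x)$ symmetrically.

\begin{lem}\label{fields}
There are polynomial vector fields $X_x(s,u)$ on $E^c(x)$, of structural degree, with these properties. Their coefficients are polynomials of total weight less than $K$ in $(z_x(s),z_x(u))$, which depend continuously on $x$ and vanish if $s=x$ or $u=x$. For large $k$ and $(s,u)\in S_k(x)\times U_k(x)$,
\[
\|X_x(s,u)\|\le Ce^{-ak},\qquad \|H_{s,u}-\exp X_x(s,u)\|_{C^q(B(0,e^{-ak/2}))}\le Ce^{-Kk}.
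\]
\end{lem}

\begin{proof}
The orbit of a point $y\in\mathcal C$ with $|y|\le e^{-2\eps k}$ follows that of $x$ during $[-k,k]$. So the loop through $y$ has labels in $S_{k-C}(y)\times U_{k-C}(y)$, and $|Hy-y|\le Ce^{-3ak}$. Interpolating with the $C^r$ bound gives $\|H-\mathrm{id}\|_{C^{r/2}}\le Ce^{-ak}$ on this ball.

Take an integer $m\ge2K/a$, write $H^*\varphi=\varphi\circ H$, and put
\begin{equation}\label{log}
X'=\sum_{i=1}^m\frac{(-1)^{i-1}}i(H^*-1)^i(\mathrm{id}).
\end{equation}
The formal logarithm of an algebra automorphism is a derivation. So for $H=\mathrm{id}+tv$ the maps $\exp X'$ and $H$ agree to order $m$ in $t$. Taylor's formula gives $H=\exp X'+O(e^{-a(m+1)k})$ in $C^q$.

On $B(0,2e^{-ak/2})$ we may replace $X'$ by its Taylor polynomial at $0$ of degree $q+m$. Its coefficients are computed, by transverse intersections, from derivatives of structurally bounded order of the foliated discs $\W^{cs}(x)$, $\W^{cu}(s)$, $\W^{cs}(u)$, $\W^{cu}(x)$, at points $O(e^{-ak})$-close to $x$. Replace these discs by their Taylor polynomials of degree $r$ at $x,s,u,x$. For large $r$ this changes the coefficients by $O(e^{-Kk})$, and turns them into smooth functions of $(z_x(s),z_x(u))$ that depend continuously on $x$.

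By \eqref{rates}, keeping only the Taylor terms of weight less than $K$ costs $O(e^{-Kk})$. Finally drop the terms that do not involve both labels. Their sum is $O(e^{-Kk})$ because $H_{s,x}=H_{x,u}=\mathrm{id}$.
\end{proof}

Formula \eqref{log} also recovers a small vector field from its time one map, with the same precision. So identities between loops pass to the $q$-jets of the fields. For labels in $S_k\times U_k$ we get the following.
\begin{description}
\item[(Time)] If $|t|\le3k$ and $(f^ts,f^tu)\in S_k(f^tx)\times U_k(f^tx)$, then the jets at $0$ of $f^t_*X_x(s,u)$ and $X_{f^tx}(f^ts,f^tu)$ differ by $O(e^{-(K-\eps')k})$.
\item[(Center)] If $|y|\le e^{-ak/2}/2$, then the jet of $X_x(s,u)$ at $y$ is, up to $O(e^{-Kk})$, that of a field $X_y$ with labels in $S_{k-C}(y)\times U_{k-C}(y)$.
\item[(Holonomy)] In \eqref{conj}, with $y\in S_k(x)$, the jet of $h^*X_y(s,u')$ at $0$ is given by the Baker--Campbell--Hausdorff series in $X_x(s,u)$ and $-X_x(y,u)$. Cutting it at length $m'\le K/a$ costs $O(e^{-am'k})$.
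\end{description}

\subsection{Using Gibbs States to Find Good Scales}\label{good}

For $w\in\Gamma$ with $w<K$, let $\V_w(x)$ be the space of functions $P\circ z_x$ on $\W^u(x)$, where $P$ has weight at most $w$. It contains the constants. Call the largest of these spaces $\V^u(x)$, and its stable analogue $\V^s(x)$.

\begin{lem}
The space $\V_w(x)$ depends only on the leaf $\W^u(x)$.
\end{lem}

\begin{proof}
Let $y\in\W^u(x)$ and $v\in\V_w(x)$. By \eqref{rates}, near $f^{-n}y$ the function $v\circ f^n$ is a smooth function of $\sigma$, with derivatives $O(e^{(w+\eps')n})$. Expand it in $z_{f^{-n}y}$ up to weight $w$. If $w'$ is the next element of $\Gamma$, we find that on each compact set $v$ is $O(e^{(w-w'+\eps')n})$-close to an element of $\V_w(y)$. This space is finite dimensional, so it contains $v$.
\end{proof}

Let $O_{w,t}$ be the set of $x$ such that the restriction of $\V_w(x)$ to the ball of radius $t$ around $x$ has dimension $\max_y\dim\V_w(y)$. It is open, and on it the restriction is injective. Let $O$ be the open set of points whose closed unstable ball of radius $\rho_2$ lies in $O_{w,\rho_1}$ for every $w<K$, and which satisfy the same condition for stable leaves.

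\begin{lem}\label{Ofull}
Every $su$-state $\nu$ has $\nu(O)=1$.
\end{lem}

\begin{proof}
The set $\bigcup_tO_{w,t}$ is nonempty, open and invariant. By \eqref{full}, $\nu(O_{w,t})\to1$ as $t\to\infty$. For large $n$ we have $f^{-n}O_{w,t}\subset O_{w,\rho_1/2}$, so the latter set has full measure. It is therefore dense in almost every unstable leaf, and such a leaf is contained in $O_{w,\rho_1}$.
\end{proof}

Given a compact set $\G\subset O$, a cell $I$ of level $k$ is \emph{good} if $f^kI$ meets $\G$. Otherwise it is \emph{bad}. For stable cells we use $f^{-k}$.

\begin{lem}\label{doubling}
There is $C_0=C_0(\G)\ge e^2$ such that, for every good cell $I$ of level $k$, every $v\in\V^u$ on its leaf and every $i\ge0$:
\begin{enumerate}
\item $\osc_{I'}v\le C_0e^{-ai}\osc_Iv$ for each cell $I'\subset I$ of level $k+i$;
\item $\osc_Ev\le C_0e^{Ki}\osc_Iv$ for each set $E\supset I$ with $\operatorname{diam}f^{k-i}E\le10\rho_2$.
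\end{enumerate}
\end{lem}

\begin{proof}
Let $x\in f^kI\cap\G$, and choose a ball of radius $\rho_1$ in $f^kI$. Consider the linear map sending a polynomial $P$ to the restriction of $P\circ z_x$ to that ball. These maps form a continuous family of constant rank over a compact set of parameters. Hence $v\circ f^{-k}=\mathrm{const.}+P\circ z_x$ on the ball, with $\|P\|\le C\osc_Iv$. Restriction is injective, so the equality holds on the whole leaf.

Now (2) follows from \eqref{rates}. For (1), the contraction on $\mathcal J$ shows that $\sigma(f^kI')$ has diameter $O(e^{-ai})$.
\end{proof}

The same reasoning gives a dichotomy. Let $P_x$ be a continuous family of polynomials in $z_x(s_1),\dots,z_x(s_\ell),z_x(u_1),\dots,z_x(u_\ell)$, with values in a continuous vector bundle. Here $\ell$ and the degree are structural. Write $|P|_{x,k}$ for its supremum on $S_k(x)^\ell\times U_k(x)^\ell$.

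\begin{lem}\label{dichotomy}
Let $K'\le K$ be structural, with $K'\notin\Gamma$. One of the following holds.
\begin{enumerate}
\item $|P|_{x,k}\le Ce^{-K'k}$ for all $x$ and $k$.
\item There is a nonempty open set $\mathcal N$ such that, for each compact $\G\subset O$, we have $|P|_{x,k}\ge e^{-K'k}$ whenever $x\in\mathcal N$, $k\ge k(\G)$ and $f^kx,f^{-k}x\in\G$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $P'$ be the part of $P$ of total weight less than $K'$. Then $|P-P'|_{x,k}\le Ce^{-K'k}$. If $|P'|_{x,0}=0$ for all $x$, we have (1). Otherwise $|P'|_{x,0}$ is bounded below on some nonempty open set $\mathcal N$.

The polynomials of total weight less than $K'$ define a space of functions on $\W^s_1(x')^\ell\times\W^u_1(x'')^\ell$. It is a sum of tensor products of the nested spaces $\V_w$, so its dimension is the same for all $x',x''\in O$. We argue as in Lemma~\ref{doubling} at $(x',x'')=(f^{-k}x,f^kx)$. This gives $|P'|_{x,0}\le Ce^{(w+\eps')k}|P'|_{x,k}$, where $w$ is the largest element of $\Gamma$ below $K'$. Since $w+\eps'<K'$, we get (2).
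\end{proof}

\subsection{Using Accessibility to Show a H\"ormander Condition}\label{horm}

Put $K_0=m_0=1$. For $0\le p<c$ choose $K_{p+1}\notin\Gamma$ and an integer $m_{p+1}$ with
\[
K_{p+1}\ge100K_p+20\bar\chi,\qquad m_{p+1}\ge10m_pK_p/a.
\]
We require $K\ge100K_c$ and $q\ge m_c+2$.

Let $\mathcal L_p(x,k)$ be the set of iterated brackets of at most $m_p$ fields $X_x(s_i,u_i)$, with labels in $S_k(x)\times U_k(x)$. Put
\[
V_p(x,k)=\sup\bigl\{|Z_1(0)\wedge\dots\wedge Z_p(0)|:Z_i\in\mathcal L_p(x,k)\bigr\},\qquad V_0=1.
\]
This is nonincreasing in $k$, and it has the form $|P|_{x,k}$. By (Time),
\begin{equation}\label{transport}
V_p(x,k)\ge C^{-1}e^{-\eps'k}\,V_p(f^tx,k+|t|)-Ce^{-Kk/2}\qquad(|t|\le3k).
\end{equation}

\begin{thm}\label{hormander}
Alternative (2) of Lemma~\ref{dichotomy} holds for $V_c$, with $K'=K_c$.
\end{thm}

\begin{proof}
Suppose not. Then there is $0\le p<c$ such that (2) holds for $V_p$ with exponent $K_p$, and (1) holds for $V_{p+1}$ with exponent $K_{p+1}$. We build a foliation of codimension $c-p$ whose leaves contain the strong leaves.

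\smallskip\noindent\emph{Step 1: a measurable bundle.}
Take $\G$ with $\mu(\G)>1/2$. For almost every $x$ there is $t$ with $f^tx\in\mathcal N$. By the ergodic theorem, for all large $k$ there is $k'\in[k+|t|,3k/2]$ with $f^{t\pm k'}x\in\G$. So \eqref{transport} gives $V_p(x,k)>e^{-2K_pk}$ for $k\ge k(x)$.

Let $D_k(x)\subset E^c(x)$ be spanned by vectors $Z_1(0),\dots,Z_p(0)$ whose wedge is that large. Its unit vectors are combinations of them with coefficients $O(e^{2K_pk})$. By the bound on $V_{p+1}$, each $Z(0)$ with $Z\in\mathcal L_{p+1}(x,k)$ is $O(e^{(2K_p-K_{p+1})k})$-close to $D_k(x)$. In particular $D_{k+1}(x)$ is $O(e^{(4K_p-K_{p+1})k})$-close to $D_k(x)$. So these planes converge to a $p$-plane $D(x)$, and for $k\ge k(x)$
\begin{equation}\label{near}
\dist(D_k(x),D(x))+\dist(Z(0),D(x))\le Ce^{-K_{p+1}k/2},\qquad Z\in\mathcal L_{p+1}(x,k).
\end{equation}
By (Time), $D$ is $Df$-invariant.

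\smallskip\noindent\emph{Step 2: the bundle is invariant under holonomies.}
Let $y\in S_k(x)$, where $k$ exceeds $k(x)$ and $k(y)$ by a large constant. Apply (Holonomy) with $m'=\lceil5K_p/a\rceil$, noting that $m'm_p\le m_{p+1}$. By \eqref{near}, the vectors spanning $Dh^{-1}D_k(y)$ are $O(e^{-5K_pk})$-close to $D(x)$. Therefore $\dist(Dh\,D(x),D(y))\le Ce^{-k}$.

Now let $x,y$ be any two typical points on one stable leaf. Choose $k_1$ with $\mu\{k(\cdot)\le k_1\}>1/2$. For infinitely many $n$ both $f^nx$ and $f^ny$ are in this set, and the estimate applies to them with $k=n-O(1)$. Pulling back costs $Ce^{2\eps n}$. Thus $Dh\,D(x)=D(y)$. The same holds along unstable leaves.

\smallskip\noindent\emph{Step 3: the bundle is smooth along the center.}
We use \cite[Theorem D]{ASV}. Over an accessible, center bunched, volume preserving $C^2$ diffeomorphism, consider a continuous bundle with compact manifold fibers and continuous stable and unstable holonomies. A measurable section which is invariant under both holonomies on a set of full measure agrees almost everywhere with a continuous section invariant under both. Applying this to the Grassmannian of $E^c$, we may assume that $D$ is continuous and everywhere invariant.

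By accessibility, any point of a center plaque is sent to any other by a germ of $C^r$ diffeomorphism preserving $D$. So the graph of $D$ over the plaque is a locally compact $C^2$-homogeneous set. Such a set is a $C^2$ submanifold \cite[Theorem B and its corollary]{Wi}. Its projection to the plaque has a regular point by Sard's theorem, so all points are regular by homogeneity. Hence $D$ is $C^2$ along center leaves. The bounds are uniform, since every point is reached from one of finitely many plaques by two short holonomies.

\smallskip\noindent\emph{Step 4: the bundle is integrable.}
Take $K'\in(K_{p+1}/3,K_{p+1}/2)\setminus\Gamma$, and apply Lemma~\ref{dichotomy} to the vectors $Z(0)\bmod D(x)$. Alternative (2) contradicts \eqref{near}. So (1) holds, and with (Center) it gives, for \emph{every} $x$,
\begin{equation}\label{tangent}
\dist(Z(y),D(y))\le Ce^{-K'k}\qquad\bigl(Z\in\mathcal L_{p+1}(x,k),\ |y|\le e^{-ak/2}/2\bigr).
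\end{equation}
Let $\lambda$ be a $C^2$ one-form on $\mathcal C$ that annihilates $D$. By interpolation, $\lambda(Z)$ has gradient $O(e^{-K'k/2})$ at $0$. So for $Z,Z'\in\mathcal L_p(x,k)$ we have, at $0$,
\[
d\lambda(Z,Z')=Z\lambda(Z')-Z'\lambda(Z)-\lambda([Z,Z'])=O(e^{-K'k/2}).
\]
Since $K'/2>4K_p$, the form $d\lambda$ vanishes on $D(x)$ for typical $x$. By accessibility $D$ is involutive everywhere. It is tangent to a subfoliation $\mathcal D$ of the center leaves, invariant under $f$ and under holonomies. By \eqref{tangent} and Lemma~\ref{fields}, a loop with labels in $S_k\times U_k$ moves its base point by $O(e^{-K'k})$ across $\mathcal D$.

\smallskip\noindent\emph{Step 5: the contradiction.}
Fix $x$. For $y$ near $x$ let $\bar y=\W^s_{loc}(y)\cap\W^{cu}_{loc}(x)$. Let $\pi(y)\in\R^{c-p}$ be the coordinate transverse to $\mathcal D$ of the point $\W^u_{loc}(\bar y)\cap\mathcal C$. Then $\pi$ is locally constant along $\W^s$ and along $\mathcal D$.

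Let $y'\in\W^u(y)$ be at a small distance $t$ from $y$, and let $u=\W^u_{loc}(\bar y)\cap\W^{cs}_{loc}(y')$. Then $\pi(y')=\pi(H^{\bar y}_{y,u}\bar y)$. For $k=\lfloor|\log t|/3\bar\chi\rfloor$, the image of this loop under $f^k$ has labels in $S_k\times U_k$. Therefore
\[
|\pi(y')-\pi(y)|\le Ce^{(\eps-K')k}=o(t).
\]
So $\pi$ is also locally constant along $\W^u$.

Nearby points in a level set of $\pi$ are joined by a short path along $\W^s$, $\W^u$ and $\mathcal D$. Hence the level sets in different charts are compatible, and they define a topological foliation of codimension $c-p>0$. Its leaves contain the strong leaves, which contradicts accessibility.
\end{proof}

\subsection{Using Dolgopyat to Show Fourier Decay}\label{dolg}

Put $\beta=(a/100K)^2$ and fix a compact set $\G\subset O$. For a real function $\Phi\in\V^s\otimes\V^u$, a stable cell $Q$ and an unstable cell $I$, write
\[
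d_I(s,s')=\osc_I\bigl(\Phi(s,\cdot)-\Phi(s',\cdot)\bigr),\qquad\omega(Q,I)=\sup_{s,s'\in Q}d_I(s,s').
\]
Lemma~\ref{doubling} applies to $\omega$ in each of its two arguments.

\begin{thm}\label{decay}
There is $\delta_0=\delta_0(\G)\in(0,1)$ with the following property. Let $Q_0,I_0$ be cells, equipped with normalized volume. Suppose $\omega(Q_0,I_0)=e^t>1$, and let $T=\lceil3t/a\rceil$. Let $|\varphi|,|\psi|\le1$ be supported on points that lie in at most $\beta T$ bad cells among those of depth $0,\dots,T-1$ below $Q_0$, respectively $I_0$. Then
\[
\Bigl|\int_{Q_0}\int_{I_0}e^{i\Phi(s,u)}\varphi(s)\psi(u)\,du\,ds\Bigr|\le Ce^{-\delta_0t}.
\]
\end{thm}

\begin{proof}
We may assume that $t$ is large. Let $\mathbb E_j$ be the average in $u$ over cells of depth $j$, and put $F_j=\mathbb E_j(e^{i\Phi}\psi)$. Fix a small $\kappa>0$. A point $s$ is \emph{flat} for a cell $I$ of depth $j$ if, on $\{s\}\times I$,
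\[
F_j\ne0\qquad\text{and}\qquad\mathbb E_j|F_{j+h}|^2\le e^{\kappa h}|F_j|^2\quad\text{for all }h\ge1.
\]

\smallskip\noindent\emph{Step 1: each depth that is not flat gives a gain.}
Let $N_j(s,u)$ count the depths in $[j,T)$ at which $s$ is not flat for the cell of $u$. Put $R_j=\mathbb E_j(|\psi|^2e^{-\kappa N_j})$. We claim that $|F_j|^2\le R_j$.

This is clear for $j\ge T$, and we descend by induction. At a flat depth $R_j=\mathbb E_jR_{j+1}$, and Jensen's inequality applies. At any other depth, either $F_j=0$ or for some $h\ge1$
\[
|F_j|^2<e^{-\kappa h}\mathbb E_j|F_{j+h}|^2\le e^{-\kappa h}\mathbb E_jR_{j+h}\le R_j.
\]
This proves the claim. By Cauchy--Schwarz it is now enough to show the following, for each $u$ with $\psi(u)\ne0$: the set of $s$ with $\varphi(s)\ne0$ and $N_0(s,u)<\delta't$ has measure at most $Ce^{-\delta't}$.

\smallskip\noindent\emph{Step 2: the flat points leave holes.}
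Put $\omega_0=C_0^{-K-1}$. A pair $(Q,I)$ of good cells is \emph{critical} if $\omega_0\le\omega(Q,I)\le1$. Suppose that $s,s'\in Q$ are both flat for $I$, which has depth $j$. Let $g=e^{i(\Phi(s',\cdot)-\Phi(s,\cdot))}$, and let $g_I$ be its mean on $I$.

On cells $h$ generations below $I$, the oscillation of $g$ is at most $C_0e^{-ah}$. By flatness, $F_{j+h}(s,\cdot)-F_j(s)$ has norm at most $(e^{\kappa h}-1)^{1/2}|F_j(s)|$ in the normalized $L^2(I)$. Expanding in martingale differences gives
\[
F_j(s')=\mathbb E_j\bigl(g\,e^{i\Phi(s,\cdot)}\psi\bigr)=F_j(s)\bigl(g_I+O(\sqrt\kappa)\bigr).
\]
Exchanging $s$ and $s'$ and multiplying, we get $|g_I|^2=1-O(\sqrt\kappa)$. So $g$ has variance $O(\sqrt\kappa)$. Its oscillation on deep cells is uniformly small, and those cells have definite measure. Hence $\osc_Ig\to0$ uniformly as $\kappa\to0$. Since $d_I(s,s')\le1$, we can fix $\kappa$ so that $d_I(s,s')<\omega_0/4$.

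On the other hand $Q$ has $d_I$-diameter at least $\omega_0$. For some $h_0=h_0(\G)$, the cells $h_0$ generations below $Q$ have $d_I$-diameter at most $\omega_0/8$. So one of them contains no flat point for $I$. We call it a \emph{hole}.

\smallskip\noindent\emph{Step 3: there are many critical pairs.}
Let $Q_l\ni s$ and $I_j\ni u$ be the cells of depths $l$ and $j$, where $\varphi(s)\psi(u)\ne0$. Consider a good depth $j\le t/4K$ of $u$. There are at least $t/4K-\beta T$ of them.

The first good depth $l$ of $s$ is at most $\beta T$, and there Lemma~\ref{doubling}(2) gives $\omega(Q_l,I_j)\ge C_0^{-2}e^{t-K(l+j)}>1$. At the last good depth $l<T$, Lemma~\ref{doubling}(1) gives $\omega(Q_l,I_j)<1$. So we can assign to $j$ two consecutive good depths $l<l'$ with
\[
\omega(Q_l,I_j)>1\ge\omega(Q_{l'},I_j).
\]
If $l'-l\le\log C_0$, then $(Q_{l'},I_j)$ is critical.

Suppose instead that $j<j'$ are assigned the same longer gap. Then
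\[
1<\omega(Q_l,I_{j'})\le C_0^2e^{K(l'-l)-a(j'-j)},
\]
so $j'-j\le(K+2)(l'-l)/a$. The longer gaps have total length at most $2\beta T$. By the choice of $\beta$, at least $t/8K$ values of $j$ remain, and each belongs to a critical pair $(Q_l,I_j)$. By Lemma~\ref{doubling}(1), each $l$ occurs in boundedly many of the critical pairs, and so does each $j$.

\smallskip\noindent\emph{Step 4: most points fall in many holes.}
Fix $u$. Mark each cell $Q$ that forms a critical pair with some $I_j\ni u$, $j<T$, and choose one such $j$ and one hole. By Step 3, each $s$ with $\varphi(s)\neq0$ lies in at least $\delta't$ marked cells.

Restrict attention to one residue class of depths modulo $h_0$. Each time $s$ enters a marked cell, it has a definite conditional probability of entering its hole before the next depth in the class. By the exponential martingale inequality, outside a set of measure $Ce^{-\delta't}$ our points lie in at least $\delta't$ holes. Each $j$ serves boundedly many nested cells, so $N_0(s,u)\ge\delta't$.
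\end{proof}

\subsection{Using Nilpotent Groups to Turn Decay into a Density}\label{nil}

Let $G_m$ be the free nilpotent Lie group of step $m$ on a given finite number of generators. We identify it with its Lie algebra $\mathfrak g_1\oplus\dots\oplus\mathfrak g_m$.

\begin{lem}\label{density}
Given $\delta>0$ there are $N$ and $A$ with the following property. Let $\nu_1,\dots,\nu_N$ be positive measures of bounded mass on a fixed ball of $\mathfrak g_1^3$, and suppose that for some $B\ge1$
\[
|\hat\nu_i(\xi_1,\xi_2,\xi_3)|\le B(1+|\xi_2|)^{-\delta}.
\]
Then the image of $\bigotimes\nu_i$ under $(Y_i)\mapsto\prod_ie^{Y_i^1}e^{Y_i^2}e^{Y_i^3}\in G_m$ has a density with $C^1$ norm at most $CB^A$. The same holds for any larger $N$, with $C$ depending on $N$.
\end{lem}

\begin{proof}
We use induction on $m$. Let $\mathcal I(\lambda)$ be the Euclidean Fourier transform of the image measure at $\lambda=(\lambda_1,\dots,\lambda_m)$. We show that for each $p\le m$ and each $R$ there is $A$ such that, with enough factors,
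\begin{equation}\label{layer}
|\mathcal I(\lambda)|\le CB^A(1+|\lambda_{>p}|)^A(1+|\lambda_p|)^{-R}.
\end{equation}
This is enough. Taking geometric means, successively for $p=1,\dots,m$ and with larger and larger $R$, gives \eqref{layer} with $\lambda_{\le p}$ in place of $\lambda_p$. For $p=m$ we then use Fourier inversion.

To prove \eqref{layer}, integrate over an initial group of factors, whose size depends on $p$ and $R$, and freeze the rest. The part of the phase coming from $\lambda_{>p}$ is a polynomial in the active variables $Y$, with coefficients $O(|\lambda_{>p}|)$. On the support, write its exponential as $\int e^{i\xi\cdot Y}\phi(\xi)\,d\xi$. Each moment of $|\phi|$ is bounded by a power of $1+|\lambda_{>p}|$. We are left with the phase $\lambda_{\le p}$, which is defined on $G_p$, and the modulated measures $e^{i\xi_i\cdot Y_i}\nu_i$.

If $p=1$ the integral factors. Each factor is at most $B(1+|\xi|)^\delta(1+|\lambda_1|)^{-\delta}$, and \eqref{layer} follows.

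Let $p\ge2$ and $\lambda_p\ne0$. Group the factors into $N'$ consecutive blocks, each long enough for the lemma to hold on $G_{p-1}$. Each block defines a complex measure $\nu$ on $G_p$. The projection of $|\nu|$ to $G_{p-1}$ has bounded support and density at most $CB^A$.

Let $\pi$ be the unitary representation of $G_p$ induced from the character $e^{i\lambda_p}$ of $\exp\mathfrak g_p$. It acts by right translation on equivariant functions, with the norm of $L^2(G_{p-1})$. Choose basis vectors $Z\in\mathfrak g_1$ and $Z'\in\mathfrak g_{p-1}$ with $|\lambda_p([Z,Z'])|\ge|\lambda_p|/C$. They generate a Heisenberg group, on which $\pi$ is a multiple of a Schr\"odinger representation. Its orthogonality relations give, for unit vectors $v,v'$,
\[
\iint|\langle\pi(e^{tZ+t'Z'})v,v'\rangle|^2\,dt\,dt'\le C|\lambda_p|^{-1}.
\]
Averaging over translates, the integral of $|\langle\pi(g)v,v'\rangle|$ over a bounded set of $G_{p-1}$ is $O(|\lambda_p|^{-1/2})$. Thus $\|\pi(\nu)\|\le CB^A|\lambda_p|^{-1/2}$.

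The exponential of our phase, cut off outside a large ball of $G_{p-1}$, is an equivariant function of bounded norm. Apply to it the operators of the last $N'-1$ blocks, and integrate the result against the first block by Cauchy--Schwarz. We get the bound $CB^{AN'}|\lambda_p|^{-(N'-1)/2}$, which proves \eqref{layer}.
\end{proof}

\begin{lem}\label{push}
Let $\Psi:G_m\to\R^c$ be a polynomial of degree at most $m$ with bounded coefficients. Suppose that some $c\times c$ minor of $D\Psi(0)$ has modulus at least $\varsigma\in(0,1)$. If $\varrho$ is supported in a fixed ball, $F$ is bounded and continuous, and $|v|\le\varsigma^5$, then
\[
\Bigl|\int\bigl(F(\Psi+v)-F(\Psi)\bigr)\varrho\Bigr|\le C\varsigma^{1/cm}\|F\|_\infty\|\varrho\|_{C^1}.
\]
\end{lem}

\begin{proof}
We may assume that $F$ is smooth. The minor is a polynomial $P$ of degree at most $cm$. By the Remez inequality, $\{|P|\le2\varsigma^2\}$ has measure $O(\varsigma^{1/cm})$ in the ball. Remove this part with a cutoff $\vartheta$ which vanishes on $\{|P|\le\varsigma^2\}$ and has gradient $O(\varsigma^{-2})$. On its support Cramer's rule gives a vector field $Z$ with $D\Psi\,Z=v$. Then
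\[
\frac d{dt}\int F(\Psi+tv)\,\vartheta\varrho=-\int F(\Psi+tv)\operatorname{div}(\vartheta\varrho Z)=O\bigl(|v|\varsigma^{-4}\|F\|_\infty\|\varrho\|_{C^1}\bigr).\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{main}}

\subsection{Damping a Single Frequency}\label{one}

\begin{thm}\label{key}
There are structural integers $J,L$, and numbers $\rho,\delta>0$, such that for $k=\lfloor j/J\rfloor$ and $n=Lk$ the functions
\[
\varphi=(A^ug)\circ f^{-n},\qquad\psi=(A^s\Delta_jh)\circ f^n
\]
satisfy $|\langle\varphi,\psi\rangle|\le Ce^{-\delta j}\|g\|_2\|h\|_2$ for all $g,h\in L^2(\mu)$ and all $j$.
\end{thm}

The proof takes the rest of this subsection. We may assume that $j$ is large.

\subsubsection{Discarding the Irregular Points}

Let $\mathcal N$ be given by Theorem~\ref{hormander}. By \eqref{full} and Lemma~\ref{Ofull}, the open set $O\cap\bigcup_tf^t\mathcal N$ has full measure for every $su$-state. These states form a compact set. So by Dini's theorem there are a compact subset $\G$ of that open set, and a Lipschitz function $b\ge\mathbf 1_{M\setminus\G}$, with $\int b\,d\nu<\beta/2$ for every $su$-state $\nu$.

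This fixes $\G$, and hence the exponent $\delta_0$ of Theorem~\ref{decay}. Take an integer $m\ge\max\{K/a,m_c\}$. Choose $N$ so that Lemma~\ref{density} holds with exponent $\delta_0/2$, for any number of generators up to $\max(\dim\V^s\cdot\dim\V^u)$. Put $\rho=1/100N$. A small $\eta>0$ will be chosen at the end.

Let $\vartheta:\R\to[0,1]$ be Lipschitz, equal to $1$ up to $\beta/2$ and to $0$ from $\beta$ on. Define
\[
w^\pm(x)=\vartheta\Bigl(\max_{\eta k\le\ell\le n/2}\ \frac1\ell\sum_{i=k}^{k+\ell-1}b(f^{\pm i}x)\Bigr),\qquad w=w^+w^-.
\]
We call $x$ \emph{regular} if $w(x)>0$. Then in each of these time windows the orbit spends a proportion at most $\beta$ outside $\G$.

A regular point satisfies
\begin{equation}\label{span}
V_c(x,k)\ge e^{-6K_ck}.
\end{equation}
Indeed, its orbit visits $\G$ during $[k,2k)$, so it visits $\mathcal N$ at some time $t\in[0,3k]$. Since $\beta$ is small, there is $k'\in[4k,5k]$ with $f^{t\pm k'}x\in\G$. Now use Theorem~\ref{hormander} and \eqref{transport}.

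We claim that
\begin{equation}\label{discard}
|\langle\varphi,(1-w)\psi\rangle|\le Ce^{-\delta'\eta k}\|g\|_2\|h\|_2.
\end{equation}
Choose neighborhoods of the $u$-states of $f$ and of $f^{-1}$ whose intersection lies in $\{\nu:\int b\,d\nu<\beta/2\}$. Where $w<1$, the empirical measure of some window is outside one of them. Accordingly $\{w<1\}\subset E_u\cup E_s$.

All the windows lie in $[-n,n]$. By large deviations and bounded distortion, $f^{-n}E_u$ has volume $O(e^{-\delta'\eta k})$ in every unit unstable ball. Hence
\[
\int_{E_u}|\varphi|^2\le\int|g|^2\,(A^u)^*\mathbf 1_{f^{-n}E_u}\le Ce^{-\delta'\eta k}\|g\|_2^2.
\]
The same bound holds for $\psi$ on $E_s$, with $h$ in place of $g$. This gives \eqref{discard}.

\subsubsection{Passing to a Random Walk}

Define averages at scale $k$ by
\[
\Pi^uF=\bigl(A^u(F\circ f^{-k})\bigr)\circ f^k,\qquad\Pi^sF=\bigl(A^s(F\circ f^k)\bigr)\circ f^{-k},
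\]
and put $\K^u=\Pi^u(\Pi^u)^*$ and $\K^s=\Pi^s(\Pi^s)^*$. The kernels of $A^u$ and $A^s$ are H\"older. So in every $L^p$ we have $\|\Pi^u\varphi-\varphi\|\le Ce^{-\alpha n}\|g\|$ and $\|\Pi^s\psi-\psi\|\le Ce^{-\alpha n}\|h\|$.

By \eqref{discard} it is enough to bound $\|\mathcal B\psi\|_2$, where $\mathcal B=(\Pi^u)^*w\Pi^s$. The spectral theorem gives
\[
\|\mathcal B\psi\|_2^{4N+2}\le\|(\mathcal B^*\mathcal B)^{2N+1}\psi\|_2\,\|\psi\|_2^{4N+1},
\]
and
\[
(\mathcal B^*\mathcal B)^{2N+1}\psi=(\Pi^s)^*w\,(\K^uw\K^sw)^{2N}\K^uw\Pi^s\psi .
\]
As an operator in $h$, the last expression is bounded on $L^1$. By interpolation it suffices to bound it on $L^\infty$ by $Ce^{-\delta'k}$.

So assume $\|h\|_\infty\le1$, and put $\Theta=\K^u(w^+\psi)$. Since $w^-$ varies by $O(e^{-ak})$ on the sets $U_k$, we have $\K^uw\Pi^s\psi=w^-\Theta+O(e^{-\alpha k})$. It remains to show that
\begin{equation}\label{goal}
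\bigl|(\K^uw\K^sw)^{2N}(w^-\Theta)(x)\bigr|\le Ce^{-\delta'k}\qquad\text{for regular }x.
\end{equation}

\begin{lem}\label{theta}
If $J\ge\bar\chi+1$, then $|\Theta|\le C$ and $\|\Theta\|_{C^\alpha}\le Ce^{2j}$. If $\phi$ is supported in a center ball of radius $e^{-k}$, then
\[
\Bigl|\int_{\W^c}\phi\,\Theta\Bigr|\le Ce^{-\alpha j+\eps'k}\|\phi\|_{C^1}.
\]
\end{lem}

\begin{proof}
Lemma~\ref{compare} gives $\|\Theta\circ f^{-k}\|_{C^\alpha}\le Ce^{j+\eps'k}$, which implies the H\"older bound.

The foliation $\W^u$ is smooth inside $cu$-leaves. So at time $k$ the last integral is the integral of $(w^+\psi)\circ f^{-k}$ over a $cu$-plaque, against a density of H\"older norm $O(e^{\eps'k}\|\phi\|_{C^1})$. Push it forward to time $n$, and put $v=\exp\bigl((n-k)\sum_{\chi>0}\chi\dim E^\chi\bigr)$.

Along $cu$-leaves the maps $f^{-i}$, $0\le i\le n$, are $Ce^{\eps'k}$-Lipschitz. The Jacobian of $f^{k-n}$ is at most $Ce^{\eps'k}/v$, and its logarithm is $Ce^{\eps'k}$-Lipschitz. So the new density, including the factor $w^+$, has H\"older norm $O(e^{\eps'k}\|\phi\|_{C^1}/v)$. Its support is close to the image of one unstable ball, so it is covered by $Ce^{\eps'k}v$ unit balls. Apply \eqref{neg} with a partition of unity.
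\end{proof}

\subsubsection{Making the Steps Independent}

Fix a regular $x$. For $(s,u)\in S_k(x)\times U_k(x)$ and $y\in\mathcal C$ with $|y|\le Ce^{-ak}$, write $[s,u,y]=\mathbf a_{s,u}(y)$. By the choice of $\rho$, the walk in \eqref{goal} only visits such points.

The orbit of $[s,u,y]$ follows that of $u$ during $[0,n]$, and that of $s$ during $[-n,0]$, with error $O(e^{-ak/2})$. So $w([s,u,y])=w^-(s)w^+(u)+O(e^{-\alpha k})$.

Let $\kappa^u(u,u')\,du'$ be the kernel of $\K^u$ on the leaf $\W^u(x)$, where $du'$ is the pullback of leaf volume by $f^k$. Define $\kappa^s$ similarly. Lemma~\ref{compare}, used at times $\pm k$, gives
\begin{align*}
\K^uF([s,u,y])&=\int\kappa^u(u,u')\,F([s,u',y])\,du'+O(e^{-\alpha k}),\\
\K^sF([s,u,y])&=\int\kappa^s(s,s')\,F\bigl([s',u,H_{s',u}^{-1}H_{s,u}y]\bigr)\,ds'+O(e^{-\alpha k}).
\end{align*}
This holds for bounded $F$, provided the integrand varies by $O(e^{-\alpha k})$ when the new label moves within $U_n(u')$, respectively $S_n(s')$.

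We apply these formulas to \eqref{goal}, starting with the innermost operator, and replace each $H$ by $\exp X$. At every stage the integrand is built from $w^\pm$, the kernels, the fields $X$ and the function $\Theta\circ\mathbf a$. Moving a label as above changes $w^\pm$ by $O(e^{-ak})$, and changes the kernels, $X$ and $\mathbf a$ by $O(e^{-\alpha n})$. By Lemmas~\ref{fields} and~\ref{theta}, all errors are therefore $O(e^{-\alpha k})$ once
\[
\alpha K\ge2J+2,\qquad\alpha L\ge2J+2.
\]

List the successive labels as $t_0=s_0=x$, $t_1=u_1$, $t_2=s_1,\dots,t_{4N}=s_{2N}$. Let $X_i$ be the field with labels $t_{i-1}$ and $t_i$, with sign $+$ for odd $i$ and $-$ for even $i$. Up to $O(e^{-\alpha k})$, the expression in \eqref{goal} is the integral over the labels of
\[
\Theta\bigl([s_{2N},u_{2N},\ \exp X_{4N}\circ\dots\circ\exp X_1(0)]\bigr),
\]
against the product of the kernels and of positive powers of the weights $w^+(u_i)$ and $w^-(s_i)$.

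Each kernel is a composition, so it has the form $\int\kappa_1(u,v)\kappa_2(v,u')\,dv$ with bounded factors. Freeze all the intermediate points $v$. The density then becomes a product of bounded functions of one label each. Also freeze $t_i$ whenever $3\mid i$ or $i>3N$. The frozen variables range over a set of bounded measure.

What remains are $N$ independent pairs $(t_{3i-2},t_{3i-1})$. Each consists of a stable and an unstable label, and determines the three fields $X_{3i-2},X_{3i-1},X_{3i}$. We must bound the integral over these pairs of
\begin{equation}\label{reduced}
F\bigl(\exp X_{3N}\circ\dots\circ\exp X_1(0)\bigr),
\end{equation}
where $F$ is $\Theta$ composed with a uniformly $C^2$ chart of a center plaque.

\subsubsection{The End Point Has a Regular Law}

Let $\hat S$ and $\hat U$ be the unions of the boundedly many cells of level $k$ that meet $S_k(x)$ and $U_k(x)$. Restrict to them the functions of $\V^s(x)$ and $\V^u(x)$ that vanish at $x$. Choose Auerbach bases of these two spaces for the supremum norm, so that this norm is uniformly equivalent to the norm of the coefficients.

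Let $Y(s,u)$ be the vector of all products of a stable basis function and an unstable one, and let $\mathfrak g_1$ be the space where it lives. Then $Y$ is bounded, and for $\Phi=\xi\cdot Y$ we have
\[
C^{-1}|\xi|\le\omega(\hat S,\hat U)\le C|\xi|.
\]
By Lemma~\ref{fields}, $X_x(s,u)=\mathcal X(Y(s,u))$ for a linear map $\mathcal X$ of norm $O(e^{-ak})$.

Let $\nu_i$ be the law of the three vectors $\pm Y$ determined by the $i$-th pair. In $\hat\nu_i(\xi_1,\xi_2,\xi_3)$, the first and third vectors depend on one label each, so they can be absorbed in the weights. We obtain boundedly many integrals as in Theorem~\ref{decay}, with $\Phi=\pm\xi_2\cdot Y$, over pairs $(Q_0,I_0)$ of cells of level $k$.

If the weights do not vanish on these cells, each contains a good cell of depth at most $\eta k+1$. By Lemma~\ref{doubling}(2),
\[
C^{-1}e^{-2K\eta k}|\xi_2|\le\omega(Q_0,I_0)\le C|\xi_2|.
\]
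Put $B=e^{6K\eta k}$ and require $L\ge20K/a$. For $B\le|\xi_2|\le e^{2Kk}$, the number $T$ of Theorem~\ref{decay} lies in $[\eta k,n/2]$, and the factors $w^\pm$ give the condition on the supports. So for $|\xi_2|\le e^{2Kk}$,
\[
|\hat\nu_i(\xi_1,\xi_2,\xi_3)|\le CB(1+|\xi_2|)^{-\delta_0/2}.
\]
Add to the middle vector an independent smooth noise of size $e^{-Kk}$. The bound then holds for all $\xi_2$, and \eqref{reduced} changes by $O(e^{2j-\alpha Kk})=O(e^{-k})$. By Lemma~\ref{density}, the product in $G_m$ of the exponentials of the $3N$ vectors has a density $\varrho$ with $\|\varrho\|_{C^1}\le CB^A$.

Extend $\mathcal X$ to $\mathfrak g_1\oplus\dots\oplus\mathfrak g_m$ by sending brackets to brackets, and put
\[
\Psi(Z)=\sum_{i\le m}\frac1{i!}\bigl(\mathcal X(Z)^i\,\mathrm{id}\bigr)(0).
\]
By the Baker--Campbell--Hausdorff formula, the point in \eqref{reduced} is $\Psi$ of that product, up to $O(e^{-amk})=O(e^{-Kk})$. So our integral equals $\int F(\Psi)\varrho+O(e^{-k})$.

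We have $D\Psi(0)Z=\mathcal X(Z)(0)$, and each element of $\mathcal L_c(x,k)$ is the image under $\mathcal X$ of a bounded $Z$. By \eqref{span}, Lemma~\ref{push} applies with $\varsigma=C^{-1}e^{-6K_ck}$. So we may replace $F$ by its mollification at scale $\varsigma^5$, with error $CB^A\varsigma^{1/cm}$. By Lemma~\ref{theta} the mollified function is at most
\[
C\varsigma^{-5(c+1)}e^{-\alpha j+\eps'k}\le Ce^{-k},\qquad\text{provided }\alpha J\ge30(c+1)K_c+2.
\]
Finally $A$ does not depend on $\eta$. So we can choose $\eta$ such that $B^A\varsigma^{1/cm}$ is exponentially small in $k$. This proves \eqref{goal}, and Theorem~\ref{key}.\qed

\subsection{Adding Up the Frequencies}

Write $\mathcal P_tg=(A^s)^*(g\circ f^{-t})$. This operator preserves integrals.

\begin{lem}\label{gain}
There are a structural integer $L'$ and $\delta>0$ such that, if $g$ is in the range of $\Delta_i$ and $t\ge L'i$, then $\|\Delta_j\mathcal P_tg\|_2\le Ce^{-\delta j}\|g\|_2$ for all $j$.
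\end{lem}

\begin{proof}
Normalize $\|g\|_2=1$, so that $\|g\|_{C^1}\le Ce^{(d+1)t/L'}$. If $j\ge t/4L$, then Lemma~\ref{compare} for $f^{-1}$ gives
\[
\|\Delta_j\mathcal P_tg\|_2\le Ce^{-\alpha j+\eps't}\|g\|_{C^1}\le Ce^{-\alpha j/2},
\]
for $L'$ large and $\eps$ small.

If $j<t/4L$, the number $n$ of Theorem~\ref{key} satisfies $2n\le t/2$. So $g'=g\circ f^{2n-t}$ is almost constant on unstable balls:
\[
\|A^ug'-g'\|_\infty\le Ce^{-at}\|g\|_{C^1}\le Ce^{-j}.
\]
Now $\mathcal P_tg=\mathcal P_{2n}g'$, and Theorem~\ref{key} says that $\|\Delta_j\mathcal P_{2n}A^u\|\le Ce^{-\delta j}$.
\end{proof}

We can now prove Theorem~\ref{main}. Let $|\psi|\le1$ have $\theta$-H\"older constant at most $1$ along stable leaves. Fix $0<\tau<\min\{\delta,\theta\}$. Put $\|\varphi\|_*=\sup_ie^{\tau i}\|\Delta_i\varphi\|_2$, which is at most $C\|\varphi\|_{C^\theta}$. Consider the bounded sequence
\[
R(n)=\sup\Bigl\{|\langle\varphi,\psi\circ f^n\rangle|:\ \int\varphi\,d\mu=0,\ \|\varphi\|_*\le1\Bigr\}.
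\]
For an integer $T\ge1$ let $t_i=T+L'i$. Let $b_i(T)$ be the supremum of $\|\mathcal P_{t_i}\Delta_i\varphi\|_*$ over the same functions $\varphi$.

Lemma~\ref{gain} gives $b_i(T)\le Ce^{-\tau i}$, uniformly in $T$. Also $b_i(T)\to0$ as $T\to\infty$ for each $i$. Indeed, large frequencies $j$ contribute little because $\tau<\delta$. Each of the others contributes a quantity that tends to zero, because $f$ is mixing and $\Delta_i,\Delta_j$ have finite rank. By dominated convergence we can fix $T$, and then a small $\gamma>0$, such that
\[
\sum_ib_i(T)e^{\gamma t_i}\le\tfrac12 .
\]

If $t_i\le n/2$, then applying $A^s$ changes $\psi\circ f^{n-t_i}$ by $O(e^{-a\theta n})$. Hence
\[
\langle\Delta_i\varphi,\psi\circ f^n\rangle=\langle\mathcal P_{t_i}\Delta_i\varphi,\psi\circ f^{n-t_i}\rangle+O(e^{-\tau i-a\theta n}).
\]
The terms with $t_i>n/2$ add up to $O(e^{-\tau n/2L'})$. After decreasing $\gamma$ we get
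\[
R(n)\le\sum_{t_i\le n/2}b_i(T)R(n-t_i)+Ce^{-\gamma n}.
\]
By induction $R(n)\le2Ce^{-\gamma n}$, which is \eqref{mix}.\qed

\subsection{The Corollaries}

\begin{proof}[Proof of Corollary~\ref{affine}]
If the center is trivial, then $F$ is Anosov and the result is classical. Otherwise, note that the derivative of an affine map is constant in an invariant framing. So $F$ has $(\Lambda,\eps/2)$-spectrum for a fixed $\Lambda$ and every $\eps$. Its splitting is dominated, so $C^1$-close maps have $(\Lambda,\eps)$-spectrum. The center foliation of $F$ is smooth, so these maps are dynamically coherent by \cite{HPS}. Now apply Theorem~\ref{main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{stat}]
A smooth diffeomorphism which is exponentially mixing for a smooth volume is Bernoulli \cite{DKR}.

Let $0\le n_1\le\dots\le n_\ell$. Along stable leaves, the function $\prod_{i\ge1}\varphi_i\circ f^{n_i-n_1}$ has H\"older norm at most $C\prod\|\varphi_i\|_{C^\theta}$. So Theorem~\ref{main} and induction give exponential mixing of all orders. This implies the central limit theorem \cite{BG}.

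Since correlations decay exponentially, the variance vanishes exactly when the centered Birkhoff sums are bounded in $L^2$. This means that $\varphi-\int\varphi\,d\mu$ is an $L^2$ coboundary. By \cite[Theorem A]{Wi} this is equivalent to the existence of a H\"older solution, and to the vanishing of the periodic cycle functionals.
\end{proof}

\appendix
\section{Appendix}

\subsection{Constants for Theorem~\ref{main}}\label{constants}

The structural constants are chosen in this order.
\begin{enumerate}
\item $a$, $\bar\chi$ and $\alpha$.
\item $K_p$ and $m_p$ (\S\ref{horm}).
\item $J$, with $J\ge\bar\chi+1$ and $\alpha J\ge30(c+1)K_c+2$.
\item $K\notin\Gamma$, with $K\ge100K_c$ and $\alpha K\ge2J+2$. Then $q$, $m$, $r$ and $\beta$.
\item $L$, with $L\ge20K/a$, and then $L'$.
\item $\eps$.
\end{enumerate}
Only then is $f$ given. It determines, in order, $\G$, $\delta_0$, $N$, $\rho$, $\eta$, $T$ and $\gamma$. None of these enters a condition on $\eps$. The set $\G$ and the time $T$ come from compactness arguments, so the rate $\gamma$ is not effective.

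\subsection{A Toy Example}\label{toy}

Let $F$ be a hyperbolic automorphism of $\mathbb T^2$, and let $\phi:\mathbb T^2\to\R$ be smooth and not cohomologous to a constant. On $\mathbb T^2\times\mathbb T^2$ consider
\[
f(x,y)=\bigl(Fx,\ y+\phi(x)(1,\sqrt2)\bigr).
\]
This map is dynamically coherent and has $(\Lambda,\eps)$-spectrum for every $\eps$. Its accessibility classes are the products of the base with the lines of slope $\sqrt2$. So every measurable union of classes has zero or full volume, but $f$ is not accessible.

There are infinitely many integer vectors $v$ with $|v\cdot(1,\sqrt2)|\le C/|v|$. The character $e^{2\pi iv\cdot y}$ has H\"older norm $O(|v|)$, and its autocorrelation has modulus at least $1/2$ up to time $|v|/C$. Hence \eqref{mix} fails. Here every central loop is a translation along one fixed line, so the conclusion of Theorem~\ref{hormander} fails as well.

\end{document}
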